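# Critical well-posedness and global expansion for the vacuum free boundary problem of the 3-D compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness of the vacuum free boundary problem for a viscous polytropic gas at scaling-critical regularity. The velocity lies in a space of type $B^{1/2}_{2,1}$, and the pressure and deformation gradient lie in $B^{3/p}_{p,1}$. The density may vanish in an arbitrary way, and no compatibility condition is needed. For both velocity and pressure, the summability index $1$ cannot be raised. When the bulk viscosity is zero, every such isolated gas cloud with $\gamma>1$ exists globally once a sufficiently strong uniform expansion is added to its initial velocity. This requires neither symmetry nor smallness.

## 1. Introduction

We study
$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla P=\operatorname{div}\mathbb S(\nabla u)&\text{in }\Omega(t),\\
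(\mathbb S(\nabla u)-PI)n=0,\qquad \mathcal V(\Gamma(t))=u\cdot n&\text{on }\Gamma(t),
\end{cases}\tag{1.1}
$$
with $u=0$ on a fixed bottom, which may be absent. Here $\mathcal V$ is the normal velocity of the free surface $\Gamma(t)$, and
$$
\mathbb S(Z)=\mu(Z+Z^T)+\lambda(\operatorname{tr}Z)I,\qquad P=c_P\rho^\gamma,
$$
with constants $\mu>0$, $2\mu+3\lambda\ge0$, $c_P>0$, $\gamma\ge1$.

### 1.1 Previous results

Gui, Wang and Wang [GWW] proved local well-posedness without compatibility conditions on the acceleration. They treat $\gamma=2$ in a periodic layer, under the following assumptions.

- The density is Lipschitz, tangentially smooth, and comparable to the distance to the free surface.
- The velocity is in $H^1$ and has twelve conormal derivatives in a weighted $L^2$ space.
- The gradient of the initial parametrization has twelve conormal derivatives in $L^2$, and its Laplacian satisfies a weighted $L^2$ bound.

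Local results for the heat-conducting system, also at high regularity, are due to Liu–Yuan [LY] and Chen–Huang–Wang–Wei [CHWW]. Without a free boundary, [GLLZ] treats vacuum without compatibility conditions in subcritical Sobolev spaces. The critical theories of Danchin [D1] and Danchin–Tolksdorf [DT] require a fixed domain and a density bounded away from zero.

To my knowledge, the existing global regularity theorems for the three-dimensional viscous problem with density vanishing at the free boundary assume symmetry. See [L1, L2] for constant viscosities and [CZZ, HXY] for density-dependent ones. In particular, the 2026 paper [HXY] records that earlier global expanding viscous solutions near affine motions were obtained only in spherical symmetry and without bulk viscosity.

### 1.2 Setting

Let $\Omega$ be a smooth bounded connected open subset of $\mathbb R^3$ or $\mathbb T^2\times\mathbb R$. Write $\partial\Omega=\Gamma\sqcup\Gamma_b$, where each part is a union of boundary components and $\Gamma_b$ may be empty. Fix $6\le p<\infty$ and set
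$$
X=B^{3/p}_{p,1}(\Omega)=(L^p,W^{1,p})_{3/p,1}\subset C(\overline\Omega).
$$
These spaces increase with $p$, and $C^\alpha(\overline\Omega)\subset X$ when $\alpha>3/p$.

A map $\eta=\mathrm{id}+\xi$, with $\xi:\Omega\to\mathbb R^3$, is *admissible* if $\nabla\eta\in X$, $\det\nabla\eta>0$ on $\overline\Omega$, and $\eta$ is injective on $\overline\Omega$. The initial domain is $\eta_0(\Omega)$, with $\eta_0$ admissible. Put $m=(\rho_0\circ\eta_0)\det\nabla\eta_0$. Our only assumption on the density is
$$
m\ge0,\qquad m\not\equiv0,\qquad \pi:=c_Pm^\gamma\in X. \tag{1.2}
$$

For a matrix $F$ with $\det F>0$, define
$$
\mathfrak a(F)Z=(\det F)\,\mathbb S(ZF^{-1})F^{-T},\qquad b(F)=(\det F)^{1-\gamma}F^{-T}.
$$
In Lagrangian coordinates, $v=u\circ\eta$ and $\rho\circ\eta=m/\det\nabla\eta$. System (1.1) becomes
$$
\eta_t=v,\quad mv_t=\operatorname{div}\Sigma,\quad \Sigma n|_\Gamma=0,\quad v|_{\Gamma_b}=0,\qquad
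\Sigma=\mathfrak a(\nabla\eta)\nabla v-\pi b(\nabla\eta). \tag{1.3}
$$

Let $H=L^2(m\,dx)$ and $V=\{\varphi\in H^1(\Omega;\mathbb R^3):\varphi|_{\Gamma_b}=0\}$. Define $M:H\to V'$ and the form $a_F$ by
$$
\langle Mh,\varphi\rangle=\int m\,h\cdot\varphi,\qquad a_F(w,\varphi)=\int\mathfrak a(F)\nabla w:\nabla\varphi .
$$
For $h\in H$, set
$$
K(\tau,h)=\inf_{\varphi\in V}\big(\|h-\varphi\|_H+\tau^{1/2}\|\varphi\|_V\big),\qquad
\kappa_T(h)=\int_0^T\tau^{-5/4}K(\tau,h)\,d\tau .
$$
The space of initial velocities is
$$
Y=\{h\in H:\ \|h\|_Y:=\|h\|_H+\kappa_1(h)<\infty\}.
$$
Since $m$ is bounded, $Y$ contains $(L^2,V)_{1/2,1}$. That space equals $B^{1/2}_{2,1}(\Omega)$ if $\Gamma_b=\emptyset$, and always contains the $H^s$ fields, $s>1/2$, that vanish on $\Gamma_b$. Note that
$$
\lim_{T\to0}\kappa_T(h)=0\quad(h\in Y),\qquad \kappa_T(h)\le4T^{1/4}\|h\|_V\quad(h\in V). \tag{1.4}
$$

We write $L^q_\tau Z=L^q(0,\tau;Z)$ and use a prime for the time derivative. An *energy solution* on $[0,T]$ is a pair $(\eta,v)$ with $v\in L^2_TV$, $\eta=\eta_0+\int_0^tv$, $F=\nabla\eta\in C([0,T];L^\infty)$ and $\inf\det F>0$, such that
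$$
\langle(Mv)',\varphi\rangle+a_F(v,\varphi)=\int\pi b(F):\nabla\varphi\quad(\varphi\in V),\qquad Mv|_{t=0}=Mv_0 . \tag{1.5}
$$
Define
$$
e_v(\tau)=\|v\|_{L^2_\tau V}+\|tv'\|_{L^2_\tau V}+\|(Mv)'\|_{L^2_\tau V'}+\|t^{3/4}\nabla v\|_{L^2_\tau X},
$$
$$
\|v\|_{E_T}=\sum_{j\ge0}\tau_j^{-1/4}e_v(\tau_j),\qquad \tau_j=2^{-j}T .
$$
An energy solution is *regular* if $\|v\|_{E_T}<\infty$ and every $\eta(t)$ is admissible.

### 1.3 Results

**Theorem 1 (critical well-posedness).** Let $\eta_0$ be admissible, assume (1.2), and let $v_0\in Y$.

1. There is a regular solution on a maximal interval $[0,T^*)$, with $T^*>0$. For $T<T^*$,
$$
v\in C([0,T];Y),\quad \nabla\eta\in C([0,T];X),\quad \nabla v\in L^1_TX,\quad t^{1/2}\nabla v\in L^2_TX .
$$
2. On each such $[0,T]$ it is the only energy solution with these data.
3. For fixed $m$, there are $T>0$ and a neighbourhood of $(\eta_0,v_0)$ whose solutions exist on $[0,T]$ and satisfy
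$$
\sup_{[0,T]}\big(\|\nabla\eta-\nabla\tilde\eta\|_X+\|v-\tilde v\|_Y\big)+\|v-\tilde v\|_{E_T}
\le C\big(\|\nabla\eta(0)-\nabla\tilde\eta(0)\|_X+\|v(0)-\tilde v(0)\|_Y\big).
$$

For a.e. $t$ the stress $\Sigma$ is continuous on $\overline\Omega$ and $\operatorname{div}\Sigma=mv_t\in L^6$. Hence the boundary conditions in (1.3) hold pointwise.

**Theorem 2 (sharpness).** Let $\Omega=\mathbb T^2\times(0,1)$, $\Gamma_b=\{x_3=0\}$, $\eta_0=\mathrm{id}$, $m=1-x_3$ and $v_0=0$. There are $c_0>0$, times $t_n\to0$, and smooth compactly supported perturbations of each of the following kinds:

- **(a)** $m$ is unchanged and $v_0^n\to0$ in $B^{1/2}_{2,r}$ for every $r>1$, in particular in $H^{1/2}$;
- **(b)** $v_0^n=0$ and $\pi_n\to\pi$ in $L^\infty\cap B^{3/p}_{p,r}$ for every $r>1$;

such that the solutions exist on $[0,t_n]$ and $\|\nabla\eta^n(t_n)-I\|_{L^\infty}\ge c_0$.

Thus the flow map, as an element of $C([0,T];C^1(\overline\Omega))$, does not depend continuously on the data in these weaker norms.

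**Theorem 3 (global solutions without symmetry).** Suppose $\Omega\subset\mathbb R^3$, $\Gamma_b=\emptyset$, $2\mu+3\lambda=0$ and $\gamma>1$. Let $(\eta_0,m,v_0)$ be any data as in Theorem 1. There is $\Lambda_0$ such that, for all $\Lambda\ge\Lambda_0$, the solution with initial velocity $v_0+\Lambda\eta_0$ is global.

Moreover, there is an admissible map $\theta_\infty$ such that, for $t\ge1$,
$$
\Big\|\frac{\nabla\eta(t)}{1+\Lambda t}-\nabla\theta_\infty\Big\|_X+\|v(t)-\Lambda\theta_\infty\|_{H^1}\le C_\Lambda\,t^{-\min\{3\gamma-3,\,1/2\}} .
$$
In particular, $(1+\Lambda t)^3\rho\circ\eta\to m/\det\nabla\theta_\infty$ uniformly.

In Eulerian variables the initial velocity in Theorem 3 is $u_0(y)+\Lambda y$, where $u_0=v_0\circ\eta_0^{-1}$.

**Theorem 4 (long lifespan with a bottom).** Suppose $\Gamma_b\ne\emptyset$. There is $c>0$, independent of $v_0$ and depending on $m$ only through an upper bound for $m$, such that
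$$
\|v_0\|_Y+\|\pi\|_X\le c\quad\Longrightarrow\quad T^*\ge c/\|\pi\|_X .
$$
Consequently, for any data as in Theorem 1, replacing $m$ by $\varepsilon m$ gives $T^*\ge c'\varepsilon^{-\gamma}$ for small $\varepsilon$.

Theorems 1, 2 and 4 hold for all the viscosities allowed above. Global existence is asserted only in the setting of Theorem 3.

### 1.4 Comparison and method

Theorem 1 covers $C^{1,\alpha}$ initial domains and all nonnegative, nonzero Hölder densities. This includes the profiles $\operatorname{dist}(\cdot,\Gamma)^\beta$ for every $\beta>0$, hence the physical vacuum profile for every $\gamma>1$. It also includes interior vacuum, and densities that vanish on only part of $\Gamma$.

All data of [GWW] are covered. Their $m^2$ is Lipschitz and their velocity belongs to $V$. Their hypotheses on $\xi_0=\eta_0-\mathrm{id}$ give $\Delta\xi_0\in L^2$ and twelve horizontal derivatives of $g=\nabla\xi_0$ in $L^2$, so also $g\in H^1$. After even reflection in $x_3$,
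$$
\sum_k(\langle k_h\rangle^{24}+\langle k_3\rangle^2)|\hat g(k)|^2<\infty .
$$
This weight dominates $\langle k_h\rangle^4\langle k_3\rangle^{5/3}$, so Cauchy–Schwarz gives $\sum|k|^{1/4}|\hat g(k)|<\infty$. Thus $g\in C^{1/4}\subset X$ for $p>12$. Their solutions are energy solutions, and so coincide with ours.

The proof never differentiates the evolution equation in space. It uses energy estimates for $v$ and $tv_t$, one elliptic estimate, and summation over dyadic time scales. The Lagrangian contraction follows the approach of [D1]. Time weights and dyadic summation were developed for inhomogeneous incompressible fluids in [PZZ, Z, D2, HSWZ]. Stabilization by expansion is the mechanism of [HJ, SS] for the Euler equations, and of [L2] for radial flows without bulk viscosity.

## 2. Elliptic estimates

### 2.1 Standard facts

The space $X$ is a separable Banach algebra in which $C^\infty(\overline\Omega)$ is dense. Composition with a smooth function is Lipschitz on bounded subsets of $X$.

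After extension to the ambient space, Bernstein's inequality gives
$$
2^{3j/p}\|\Delta_jg\|_{L^p}\le C\min\{2^{j/2}\|g\|_{H^1},\,2^{-j/2}\|g\|_{W^{1,6}}\}.
$$
Summing in $j$,
$$
\|g\|_X\le C\|g\|_{H^1}^{1/2}\|g\|_{W^{1,6}}^{1/2}. \tag{2.1}
$$

For $x_0\in\overline\Omega$, let $\chi_r=\chi((\cdot-x_0)/r)$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. Then
$$
\lim_{r\to0}\|\chi_r(g-g(x_0))\|_X=0\qquad(g\in X). \tag{2.2}
$$
Indeed, the inequality $\|h\|_X\le C\|h\|_{L^p}^{1-3/p}\|h\|_{W^{1,p}}^{3/p}$ shows that $\|\chi_r\|_X\le C$, and that the norm in (2.2) is $O(r)$ for smooth $g$. Density gives the general case.

We use two classical results.

**Korn's inequality** [Da]. On a bounded Lipschitz domain in dimension three,
$$
\|u\|_{H^1}\le C(\|\mathbb D^0u\|_{L^2}+\|u\|_{L^2}),\qquad \mathbb D^0u=\nabla u+\nabla u^T-\tfrac23(\operatorname{div}u)I.
$$
Solutions of $\mathbb D^0u=0$ are locally polynomials of degree at most two. The periodic version of the inequality follows by a partition of unity. We combine it with the pointwise bound $\mathbb S(\nabla u):\nabla u\ge\frac\mu2|\mathbb D^0u|^2$.

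**The Lamé system.** Let $Q$ be a constant matrix with $\det Q>0$. Let $w=\mathcal R_Q(f,G)\in V$ be the Lax–Milgram solution of
$$
a_Q(w,\varphi)+\int w\cdot\varphi=\int f\cdot\varphi+G:\nabla\varphi\qquad(\varphi\in V).
$$
Then
$$
\|w\|_{W^{k+1,q}}\le C(\|f\|_{L^q}+\|G\|_{W^{k,q}}),\qquad k=0,1,\quad 2\le q<\infty. \tag{2.3}
$$
After the substitution $y=Qx$, this is the constant-coefficient Lamé system on a smooth domain, with Dirichlet and traction conditions on disjoint boundary components. The case $k=1$ is the Agmon–Douglis–Nirenberg theory [ADN]. The case $k=0$ follows by duality and interpolation [Se].

By interpolation, $G\mapsto\nabla\mathcal R_Q(0,G)$ is bounded on $X$. Together with (2.1), this gives
$$
\|\nabla w\|_{L^6}\le C(\|f\|_{L^2}+\|G\|_{L^6}),\qquad
\|\nabla w\|_X\le C\big(\|f\|_{L^2}^{1/2}\|f\|_{L^6}^{1/2}+\|G\|_X\big). \tag{2.4}
$$

### 2.2 Variable coefficients

**Lemma 5.** Let $\eta_0$ be admissible and $F_0=\nabla\eta_0$. There are $\delta\in(0,1]$ and $c,C>0$ such that the following hold for all $F$ in $\mathcal U=\{F:\|F-F_0\|_X\le\delta\}$.

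1. We have $\det F\ge c$. Every map $\eta=\mathrm{id}+\xi$ with $\nabla\eta\in\mathcal U$ is admissible.
2. For $\varphi\in V$,
$$
a_F(\varphi,\varphi)+\|\varphi\|_H^2\ge c\|\varphi\|_V^2 . \tag{2.5}
$$
3. If $w\in V$, $f\in L^6$, $G\in X$, and $a_F(w,\varphi)=\int f\cdot\varphi+G:\nabla\varphi$ for all $\varphi\in V$, then $\nabla w\in X$ and
$$
\|\nabla w\|_X\le C\big(\|f\|_{L^2}^{1/2}\|f\|_{L^6}^{1/2}+\|G\|_X+\|w\|_V\big). \tag{2.6}
$$

If $\Gamma_b\neq\emptyset$, the term $\|\varphi\|_H^2$ in (2.5) can be omitted, and $\delta,c,C$ do not depend on $m$.

*Proof.* (1) The map $\eta_0$ is bi-Lipschitz, and $\eta-\eta_0$ has Lipschitz constant at most $C\delta$. Take $\delta$ small.

(2) The inequality is stable under small $L^\infty$ changes of $F$, so take $F=F_0$. Korn's inequality on the $C^1$ domain $\eta_0(\Omega)$ gives (2.5) with $L^2$ in place of $H$.

If (2.5) failed, Rellich's theorem would give a nonzero $\varphi\in V$ with $a_{F_0}(\varphi,\varphi)=0$ and $\varphi=0$ on $\{m>0\}$. Then $u=\varphi\circ\eta_0^{-1}$ satisfies $\mathbb D^0u=0$, so it is analytic. It vanishes on a set of positive measure, hence everywhere. This is a contradiction.

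If $\Gamma_b\ne\emptyset$, the same argument works without the $H$ term, because a solution of $\mathbb D^0u=0$ that vanishes on a $C^1$ surface is zero. To see this, note that $\nabla u=z\otimes n$ on the surface for some vector $z$, and $\mathbb D^0u=0$ forces $z=0$. Applying this to each $\partial_iu$ shows that $\nabla^2u$ also vanishes there. Since $u$ is locally quadratic, $u=0$.

(3) For $x_0\in\overline\Omega$, put $Q=F_0(x_0)$ and $\mathfrak c=\chi_r(\mathfrak a(F)-\mathfrak a(Q))$. Consider the operator
$$
\mathcal TZ=\nabla\mathcal R_Q(0,\mathfrak cZ).
$$
By (2.2), if $F=F_0$ and $r=r(x_0)$ is small, then $\mathcal T$ has norm at most $1/4$ on each of $L^2$, $L^6$ and $X$. Cover $\overline\Omega$ by finitely many balls $B(x_0,r(x_0))$. Decrease $\delta$ so that the corresponding norms are at most $1/2$ for all $F\in\mathcal U$.

Let $\psi$ belong to a subordinate smooth partition of unity. Testing the equation with $\psi\varphi$ gives
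$$
(1+\mathcal T)\nabla(\psi w)=\nabla\mathcal R_Q(\psi f+f_1,G_1),
$$
where
$$
f_1=(G-\mathfrak a(F)\nabla w)\nabla\psi+\psi w,\qquad G_1=\psi G+\mathfrak a(F)(w\otimes\nabla\psi).
$$
The same Neumann series inverts $1+\mathcal T$ on all three spaces. Since $V\subset L^6$, the first estimate in (2.4) gives, after summing over $\psi$,
$$
\|w\|_{W^{1,6}}\le C(\|f\|_{L^2}+\|G\|_X+\|w\|_V).
$$
Since $W^{1,6}\subset X$, the same quantity bounds $\|f_1\|_{L^6}+\|G_1\|_X$. Apply the second estimate in (2.4) separately to $(\psi f,0)$ and $(f_1,G_1)$. As $\|f\|_{L^2}\le C\|f\|_{L^6}$, this proves (2.6). ∎

From now on, constants depend on $m$ only through Lemma 5 and an upper bound for $m$, unless stated otherwise.

## 3. The linear problem

### 3.1 Preliminaries

For a function $h$ with values in a Hilbert space, integration of $(t\|h\|^2)'$ gives
$$
\sup_{0<t\le\tau}t\|h(t)\|^2\le\|h\|_{L^2_\tau}^2+2\|h\|_{L^2_\tau}\|th'\|_{L^2_\tau}. \tag{3.1}
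$$
There is no contribution from $t=0$, because $h\in L^2$ implies $\liminf_{t\to0}t\|h(t)\|^2=0$.

If $v\in L^2_TV$ and $(Mv)'\in L^2_TV'$, then $v\in C([0,T];H)$ and $\frac d{dt}\|v\|_H^2=2\langle(Mv)',v\rangle$. This is Lions' lemma, which remains valid for degenerate $M$ [Sh, §III.3].

Suppose that $(Mv)'+a_{F(t)}(v,\cdot)=\ell$, where the forms are uniformly bounded and satisfy (2.5). Gronwall's inequality gives, for $\tau\le2$,
$$
\|v\|_{L^\infty_\tau H}+\|v\|_{L^2_\tau V}\le C\big(\|v(0)\|_H+\|\ell\|_{L^2_\tau V'}\big). \tag{3.2}
$$

For coefficient paths $h\in C([0,T];X)$ and matrix fields $G$, define
$$
\|h\|_{\mathcal Z}=\sup_{[0,T]}\|h\|_X+\|t^{1/2}h'\|_{L^2_TX},
$$
$$
g_G(\tau)=\|G\|_{L^2_\tau L^2}+\|tG'\|_{L^2_\tau L^2}+\|t^{3/4}G\|_{L^2_\tau X}.
$$
The paths with finite $\mathcal Z$ norm form a Banach space. By the chain rule, $F\mapsto\mathfrak a(F)$ and $F\mapsto b(F)$ are bounded and Lipschitz in this norm on $\{\|F-F_0\|_{\mathcal Z}\le\delta\}$, uniformly in $T$.

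We have the product estimates
$$
g_{h\nabla v}(\tau)\le C\|h\|_{\mathcal Z}\,e_v(\tau),\qquad
g_{h\pi}(\tau)\le C\|h\|_{\mathcal Z}\big(\tau^{1/2}\|\pi\|_{L^2}+\tau^{5/4}\|\pi\|_X\big). \tag{3.3}
$$
The only term that is not immediate is
$$
\|th'\nabla v\|_{L^2_\tau L^2}\le\|t^{1/2}h'\|_{L^2_\tau L^\infty}\sup_{t\le\tau}t^{1/2}\|v(t)\|_V,
$$
and (3.1) controls it.

### 3.2 The main estimate

**Proposition 6.** Let $T\le2$. Let $F\in C([0,T];\mathcal U)$ satisfy $\|t^{1/2}F'\|_{L^2_TX}\le1$. If $v_0\in H$ and $g_G(T)<\infty$, then the problem
$$
\langle(Mv)',\varphi\rangle+a_{F(t)}(v,\varphi)=\int G:\nabla\varphi\quad(\varphi\in V),\qquad v(0)=v_0, \tag{3.4}
$$
has a unique solution $v\in L^2_TV$. It satisfies
$$
e_v(\tau)\le C\big(K(\tau,v_0)+g_G(\tau)\big)\qquad(0<\tau\le T), \tag{3.5}
$$
with $C$ independent of $\tau$, $T$ and $F$.

*Proof.* Uniqueness follows from (3.2). Write $A(t):V\to V'$ for the operator of $a_{F(t)}$, and $\ell(t)\in V'$ for the right side of (3.4).

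*Approximation.* Take increasing finite-dimensional spaces $V_n$ with dense union in $V$. Choose $v_0^n\in V_n$ with $v_0^n\to v_0$ in $H$. Then choose $\varepsilon_n\downarrow0$ with $\varepsilon_n\|v_0^n\|_{L^2}^2\to0$. Let $M_n$ correspond to the weight $m+\varepsilon_n$, and solve the ordinary differential equation
$$
M_nv_n'+Av_n=\ell\quad\text{on }V_n,\qquad v_n(0)=v_0^n .
$$
Estimate (3.2) holds for these Galerkin problems uniformly in $n$, with $H$ replaced by $L^2((m+\varepsilon_n)dx)$.

*Estimate of $v_n$.* Fix $\varphi\in\bigcup_kV_k$. For large $n$, the function $v_n-\varphi$ solves the Galerkin equation with source $\ell-A\varphi$. Apply (3.2), let $n\to\infty$, and take the infimum over $\varphi$. This gives
$$
\limsup_n\|v_n\|_{L^2_\tau V}\le C\big(K(\tau,v_0)+g_G(\tau)\big). \tag{3.6}
$$

*Estimate of $z_n=tv_n'$.* By (3.1), $\|\ell(t)\|_{V'}=O(t^{-1/2})$. Hence, for fixed $n$, $z_n$ is bounded and tends to zero as $t\to0$. Differentiating the Galerkin equation gives
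$$
M_nz_n'+Az_n=\ell+t\ell'-Av_n-tA'v_n\quad\text{on }V_n .
$$
By the assumption on $F'$ and (3.1),
$$
\|tA'v_n\|_{L^2_\tau V'}\le C\big(\|v_n\|_{L^2_\tau V}+\|v_n\|_{L^2_\tau V}^{1/2}\|z_n\|_{L^2_\tau V}^{1/2}\big).
$$
Now (3.2) and Young's inequality give
$$
\|z_n\|_{L^2_\tau V}\le C\big(\|v_n\|_{L^2_\tau V}+g_G(\tau)\big). \tag{3.7}
$$

A subsequence of $(v_n,z_n)$ converges weakly in $L^2_TV$ to $(v,tv')$, where $v$ solves (3.4). Estimates (3.6), (3.7) and the equation bound the first three terms of $e_v(\tau)$ by the right side of (3.5).

*Spatial regularity.* We have
$$
\int_0^\tau t\|v'\|_H^2\,dt=\int_0^\tau\langle(Mv)',tv'\rangle\,dt\le\|(Mv)'\|_{L^2_\tau V'}\|tv'\|_{L^2_\tau V}.
$$
For a.e. $t$, apply (2.6) with $f=-mv'(t)$. Since $\|f\|_{L^2}\le C\|v'\|_H$ and $\|f\|_{L^6}\le C\|v'\|_V$,
$$
t^{3/4}\|\nabla v\|_X\le C\Big[\big(t^{1/2}\|v'\|_H\big)^{1/2}\big(t\|v'\|_V\big)^{1/2}+t^{3/4}\|G\|_X+\|v\|_V\Big].
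$$
Taking the $L^2(0,\tau)$ norm completes the proof. ∎

### 3.3 Embeddings of $E_T$

**Lemma 7.** If $\|v\|_{E_T}<\infty$, then
$$
\|\nabla v\|_{L^1_TX}+\|t^{1/2}\nabla v\|_{L^2_TX}\le C\|v\|_{E_T}, \tag{3.8}
$$
with an absolute constant $C$. Moreover, $v\in C([0,T];Y)$ and $\sup_t\|v(t)\|_Y\le C_T\|v\|_{E_T}$.

*Proof.* On $(\tau_{j+1},\tau_j)$, both norms on the left of (3.8) are at most $C\tau_j^{-1/4}e_v(\tau_j)$. Summing gives (3.8).

For $0\le t\le\tau$, Lions' lemma and (3.1) give
$$
\|v(t)-v(\tau)\|_H^2\le2\|(Mv)'\|_{L^2_\tau V'}\|v-v(\tau)\|_{L^2_\tau V}\le Ce_v(\tau)^2 .
$$
Choosing $\varphi=v(\tau)$ in the definition of $K$, we get $K(\tau,v(t))\le Ce_v(\tau)$. For $\tau\le t$, the choice $\varphi=v(t)$ gives $K(\tau,v(t))\le(\tau/t)^{1/2}e_v(t)$. Therefore
$$
\sup_{0\le t\le\tau_j}\kappa_{\tau_j}(v(t))\le C\sum_{i\ge j}\tau_i^{-1/4}e_v(\tau_i),
$$
and the right side tends to zero as $j\to\infty$.

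We also have $\|h\|_Y\le\kappa_\tau(h)+C_\tau\|h\|_H$, $v\in C([0,T];H)$, and $\sup_t\|v(t)\|_H\le C_Te_v(T)$. These facts give the bound in $Y$ and continuity at $t=0$. For $t>0$, $v$ is continuous in $V$, hence in $Y$. ∎

## 4. Proof of Theorem 1

Set
$$
N_T=\kappa_T(v_0)+T^{1/4}\|\pi\|_{L^2}+T\|\pi\|_X .
$$

**Proposition 8.** There are $\varepsilon_0,C>0$ with the following property. Suppose $\|\nabla\eta_*-F_0\|_X\le\delta/2$, $T\le1$ and $N_T\le\varepsilon_0$. Then there is a regular solution on $[0,T]$ with data $(\eta_*,v_0)$, and
$$
\|v\|_{E_T}+\|\nabla\eta-\nabla\eta_*\|_{\mathcal Z}\le CN_T. \tag{4.1}
$$
Two such solutions with the same $m$ satisfy
$$
\|v-\tilde v\|_{E_T}+\|\nabla\eta-\nabla\tilde\eta\|_{\mathcal Z}\le C\big(\|\nabla\eta_*-\nabla\tilde\eta_*\|_X+\kappa_T(v_0-\tilde v_0)\big). \tag{4.2}
$$

*Proof.* Put $F_*=\nabla\eta_*$. For a path $F$ with $\|F-F_*\|_{\mathcal Z}\le\delta/2$, let $v$ solve (3.4) with $G=\pi b(F)$. Define
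$$
\Psi(F)(t)=F_*+\int_0^t\nabla v .
$$
The function $K(\cdot,h)$ is nondecreasing and $K(2\tau,h)\le\sqrt2K(\tau,h)$. Hence
$$
\sum_j\tau_j^{-1/4}K(\tau_j,h)\le C\kappa_T(h). \tag{4.3}
$$
Summing (3.5) over the dyadic times and using (3.3) and (3.8), we obtain
$$
\|\Psi(F)-F_*\|_{\mathcal Z}\le C\|v\|_{E_T}\le CN_T .
$$

Now take two paths $F,\tilde F$ and initial velocities $v_0,\tilde v_0$. The difference $v-\tilde v$ solves (3.4) with coefficient $F$ and
$$
G=\pi\big(b(F)-b(\tilde F)\big)-\big(\mathfrak a(F)-\mathfrak a(\tilde F)\big)\nabla\tilde v .
$$
The same estimates give
$$
\|v-\tilde v\|_{E_T}\le C\kappa_T(v_0-\tilde v_0)+C\varepsilon_0\|F-\tilde F\|_{\mathcal Z}. \tag{4.4}
$$
For small $\varepsilon_0$, the map $\Psi$ is therefore a contraction of the ball into itself. Its fixed point is the gradient of $\eta=\eta_*+\int_0^tv$, and $\eta(t)$ is admissible by Lemma 5. This proves existence and (4.1).

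For two fixed points, (3.8) gives $\|F-\tilde F\|_{\mathcal Z}\le\|F_*-\tilde F_*\|_X+C\|v-\tilde v\|_{E_T}$. Together with (4.4), this proves (4.2). ∎

By (1.4), $N_T\le\varepsilon_0/2$ for small $T$. Then $N_T\le\varepsilon_0$ on a neighbourhood of $v_0$ in $Y$. Proposition 8 and Lemma 7 give local existence, the stated regularity, and part (3).

**Uniqueness.** Let $(\eta,v)$ be regular, and let $(\tilde\eta,\tilde v)$ be an energy solution on $[0,T]$ with the same data. Let $t_0$ be the largest time up to which they agree, and suppose $t_0<T$.

Apply Lemma 5 at $\eta(t_0)$. Since $\tilde F=\nabla\tilde\eta$ is continuous in $L^\infty$, the forms $a_{\tilde F(t)}$ satisfy (2.5) uniformly on $J=(t_0,t_0+\tau)$ for small $\tau$. The difference $w=\tilde v-v$ vanishes in $H$ at $t_0$. It solves (3.4) with coefficient $\tilde F$ and
$$
G=\pi\big(b(\tilde F)-b(F)\big)-\big(\mathfrak a(\tilde F)-\mathfrak a(F)\big)\nabla v .
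$$
For $t\in J$ we have $\|\tilde F(t)-F(t)\|_{L^2}\le(t-t_0)^{1/2}\|w\|_{L^2(J;V)}$. So (3.2) gives
$$
\|w\|_{L^2(J;V)}\le C\big(\tau\|\pi\|_{L^\infty}+\|t^{1/2}\nabla v\|_{L^2(J;L^\infty)}\big)\|w\|_{L^2(J;V)} .
$$
The factor on the right tends to zero with $\tau$. Hence $w=0$ on $J$ for small $\tau$, a contradiction.

Uniqueness allows local regular solutions to be glued into a maximal one. This proves Theorem 1. ∎

**Continuation principle.** If $T^*<\infty$, the following cannot both hold as $t\uparrow T^*$:

- $\|v(t)\|_V$ stays bounded;
- $\nabla\eta(t)$ converges in $X$ to the gradient of an admissible map.

Otherwise, use the limiting map as the centre in Lemma 5. By (1.4) and Proposition 8, the solution restarts from every time close to $T^*$ with a uniform lifespan, contradicting maximality.

**Remark.** The space $X\cap H^1$ has all the properties of $X$ used in these proofs: the algebra, density and composition properties, (2.1), (2.2) and (2.4). For (2.4), use (2.3) with $k=1$, $q=2$. Thus Theorems 1 and 3 also hold with $X\cap H^1$ in place of $X$. In that case $v\in L^1_TH^2$, so the solution is strong in the usual sense.

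## 5. Proof of Theorem 2

Fix $x_0\in\Omega$. Choose $\phi\in C_c^\infty(B(0,1))$ with $\phi(x)=x_1x_2$ on $B(0,1/2)$. For a small fixed $\varepsilon>0$ and large $n$, put
$$
\Phi_n=\frac\varepsilon n\sum_{j=n+1}^{2n}4^{-j}\phi(2^j(x-x_0)),\qquad \xi_n=\nabla\Phi_n,\qquad q_n=(2\mu+\lambda)\Delta\Phi_n,\qquad t_n=\frac1{\log n}.
$$
Then $\partial_2(\xi_n)_1(x_0)=\varepsilon$ and $\|\xi_n\|_V\to0$. Integration by parts gives
$$
a_I(\xi_n,\varphi)=\int q_n\operatorname{div}\varphi\qquad(\varphi\in V). \tag{5.1}
$$
Define the two families of data by
$$
\text{(a)}\quad v_0^n=-\nabla q_n/m,\quad\pi_n=\pi;\qquad\qquad
\text{(b)}\quad v_0^n=0,\quad\pi_n=\pi+q_n/t_n .
$$

*Size of the data.* The function $(\Delta\phi)(2^j(\cdot-x_0))$ has $L^p$ norm $O(2^{-3j/p})$ and $W^{1,p}$ norm $O(2^{j(1-3/p)})$. Its gradient divided by $m$ has $L^2$ norm $O(2^{-j/2})$ and $V$ norm $O(2^{j/2})$. The discrete $J$-method of real interpolation [BL, Chapter 3] therefore gives, for $1\le r\le\infty$,
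$$
\|q_n\|_{B^{3/p}_{p,r}}+\|\nabla q_n/m\|_{(L^2,V)_{1/2,r}}\le C\varepsilon n^{1/r-1}.
$$
The summands of $q_n$ are supported in annuli with disjoint interiors, so $\|q_n\|_{L^\infty}\le C\varepsilon/n$. This proves the convergences stated in (a) and (b).

For large $n$, the densities $m_n=(\pi_n/c_P)^{1/\gamma}$ are well defined and uniformly bounded. Since $\Gamma_b\neq\emptyset$, the constants in Sections 2–4 are uniform in $n$. In both cases $N_{t_n}\le C\varepsilon+o(1)$. For small $\varepsilon$ and large $n$, Proposition 8 gives a solution $(\eta,v)=(\eta^n,v^n)$ on $[0,t_n]$ with
$$
\|v\|_{E_{t_n}}+\|F-I\|_{\mathcal Z}\le C\varepsilon,\qquad F=\nabla\eta. \tag{5.2}
$$

*The deformation at time $t_n$.* In both cases
$$
\int m_nv_0^n\cdot\varphi+t_n\int\pi_n\operatorname{div}\varphi=\int(q_n+t_n\pi)\operatorname{div}\varphi .
$$
Integrate (1.5) over $(0,t_n)$ and subtract (5.1). The function $h_n=\eta(t_n)-\mathrm{id}-\xi_n$ satisfies
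$$
a_I(h_n,\varphi)=-\int m_nv(t_n)\cdot\varphi+\int(t_n\pi I+G_n):\nabla\varphi,
$$
where
$$
G_n=\int_0^{t_n}\big[\pi_n(b(F)-I)-(\mathfrak a(F)-\mathfrak a(I))\nabla v\big]\,dt .
$$
By (5.2), (3.8) and $t_n\|\pi_n\|_X\le C\varepsilon$, we have $\|G_n\|_X\le C\varepsilon^2$.

Since $\|v_0^n\|_{L^2}\le C2^{-n/2}$, estimate (3.2) gives $\|m_nv(t_n)\|_{L^2}\le Ct_n^{1/2}$. From (5.2), $e_v(t_n)\le Ct_n^{1/4}$. Hence $\|m_nv(t_n)\|_{L^6}\le Ct_n^{-1/4}$ by (3.1), and $\|h_n\|_V\to0$. Now (2.6) gives
$$
\limsup_n\|\nabla h_n\|_X\le C\varepsilon^2 .
$$
All constants are independent of $\varepsilon$. If $\varepsilon$ is small enough, then $\partial_2\eta^n_1(t_n,x_0)\ge\varepsilon/2$ for large $n$. ∎

## 6. Long-time results

### 6.1 An estimate on unit time intervals

Let $\alpha,\beta:[0,\infty)\to(0,1]$ be smooth, with $\alpha$ nonincreasing and $|s\beta'(s)|\le2\gamma$. Suppose $w\in L^2(0,S;V)$ solves
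$$
\langle(Mw)',\varphi\rangle+a_F(w,\varphi)=\beta\int\pi b(F):\nabla\varphi,\qquad
F=F_0+\int_0^s\alpha\nabla w,\qquad w(0)=v_0 . \tag{6.1}
$$
Set
$$
D(S)=\int_0^S\|F'\|_X\,ds+\Big(\int_0^S\min\{s,2\}\|F'\|_X^2\,ds\Big)^{1/2}.
$$

**Lemma 9.** Suppose $D(S)\le\delta$. Then, for $0<s\le S$,
$$
\min\{s,1\}^{1/2}\|w(s)\|_V\le C\Big(\sup_{[0,s]}\|w\|_H+\|\pi\|_X\Big). \tag{6.2}
$$
Moreover, for $0<\varepsilon\le1$,
$$
\begin{aligned}
D(S)\le{}&C\big(\kappa_\varepsilon(v_0)+\varepsilon^{1/4}\|\pi\|_X\big)+C\alpha(\varepsilon)\big(\|v_0\|_Y+\|\pi\|_X\big)\\
&+C\sum_{k\in\mathbb N,\ 1\le k<S}\alpha(k)\big(\|w(k-1)\|_H+\|\pi\|_X\big).
\end{aligned}\tag{6.3}
$$
The constants are independent of $S,\varepsilon,\alpha,\beta$.

*Proof.* The hypothesis gives $F(s)\in\mathcal U$ on $[0,S]$. For an integer $k\ge1$ with $k-1<S$, consider the interval $[k-1,k+1]\cap[0,S]$, with shifted time $t=s-k+1$.

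Since $t\le\min\{s,2\}$, the path $F$ satisfies the hypotheses of Proposition 6 there. Also $|t\beta'|\le2\gamma$, so (3.3) gives $g_{\beta\pi b(F)}(\tau)\le C\tau^{1/2}\|\pi\|_X$. By uniqueness for the linear problem, in shifted time,
$$
e_w(\tau)\le C\big(K(\tau,w(k-1))+\tau^{1/2}\|\pi\|_X\big). \tag{6.4}
$$
Together with (3.1) and $K(\tau,h)\le\|h\|_H$, this gives (6.2). It also gives
$$
\|\nabla w\|_{L^2([k,k+1]\cap[0,S];X)}\le C\big(\|w(k-1)\|_H+\|\pi\|_X\big).
$$

For $T\le\min\{1,S\}$, sum (6.4) with $k=1$ over the times $2^{-j}T$. By (4.3) and (3.8),
$$
\|\nabla w\|_{L^1_TX}+\|s^{1/2}\nabla w\|_{L^2_TX}\le C\big(\kappa_T(v_0)+T^{1/4}\|\pi\|_X\big).
$$
To obtain (6.3), use $F'=\alpha\nabla w$ and split $[0,S]$ at $\varepsilon,1,2,\dots$. ∎

### 6.2 Proof of Theorem 3

Here constants may depend on $(\eta_0,m,v_0)$. They do not depend on $\Lambda\ge1$ unless this is indicated.

*Step 1: rescaling.* Let $(\eta,v)$ be the maximal solution with initial velocity $v_0+\Lambda\eta_0\in Y$. Define
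$$
R=1+\Lambda t,\qquad \theta=\eta/R,\qquad F=\nabla\theta,\qquad w=Rv-\Lambda\eta,\qquad s=t+\tfrac12\Lambda t^2 .
$$
Then $ds=R\,dt$, $R^2=1+2\Lambda s$, and
$$
v=\Lambda\theta+w/R,\qquad \partial_sw=\partial_tv,\qquad \partial_s\theta=R^{-3}w,\qquad w(0)=v_0 .
$$
The coefficients are homogeneous:
$$
\mathfrak a(RF)=R\,\mathfrak a(F),\qquad b(RF)=R^{2-3\gamma}b(F).
$$
Because the bulk viscosity vanishes,
$$
\mathfrak a(F)F=(2\mu+3\lambda)(\det F)F^{-T}=0 .
$$
Hence $\mathfrak a(\nabla\eta)\nabla v=\mathfrak a(F)\nabla w$. So $(F,w)$ solves (6.1) on $[0,S^*)$, where $S^*=s(T^*)$, with
$$
\alpha=(1+2\Lambda s)^{-3/2},\qquad \beta=(1+2\Lambda s)^{1-3\gamma/2}.
$$
These functions satisfy the hypotheses of Section 6.1. By Theorem 1, $D(S)$ is finite and continuous on $[0,S^*)$, and $D(0)=0$.

*Step 2: growth of $w$.* Suppose $D(S)\le\delta$. Test (6.1) with $w$ and use (2.5):
$$
\tfrac12\tfrac d{ds}\|w\|_H^2+a_F(w,w)\le C\beta\big(a_F(w,w)^{1/2}+\|w\|_H\big).
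$$
Since $a_F(w,w)\ge0$ and $\beta\le1$, Young's inequality gives
$$
\tfrac d{ds}(1+\|w\|_H^2)^{1/2}\le C\beta .
$$
Put $\sigma=\max\{2-\frac{3\gamma}2,\frac14\}$. Then $\beta\le(1+s)^{\sigma-1}$, and $\sigma<\frac12$ because $\gamma>1$. Therefore
$$
\|w(s)\|_H\le C(1+s)^\sigma\qquad(0\le s\le S). \tag{6.5}
$$

*Step 3: closing the estimate.* By (6.3) and (6.5),
$$
D(S)\le C\big(\kappa_\varepsilon(v_0)+\varepsilon^{1/4}\big)+C(\Lambda\varepsilon)^{-3/2}+C\Lambda^{-3/2}\sum_{k\ge1}k^{\sigma-3/2}.
$$
The series converges. Choose first $\varepsilon$ small and then $\Lambda_0$ large, so that the right side is at most $\delta/2$ for $\Lambda\ge\Lambda_0$. By continuity, $D(S)\le\delta/2$ for all $S<S^*$.

Suppose $S^*<\infty$. By (6.2) and (6.5), $w$ is bounded in $V$ near $S^*$. Hence $\theta$ converges in $V$ and $v$ stays bounded in $V$. Since $F'\in L^1(0,S^*;X)$, $F$ converges in $X$ to an element of $\mathcal U$. The limit of $\theta$ is thus admissible, and so is the limit of $\eta=R\theta$. This contradicts the continuation principle. Hence $T^*=\infty$.

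*Step 4: asymptotics.* For integers $k\ge1$, (6.4) and (6.5) give
$$
\sup_{[k,k+1]}\|w\|_V+\|\nabla w\|_{L^2(k,k+1;X)}\le Ck^\sigma .
$$
Since $\partial_s\theta=\alpha w$, the map $\theta$ converges to some $\theta_\infty$ with $\nabla\theta_\infty\in\mathcal U$. This limit is admissible, and for $s\ge1$,
$$
\|\theta-\theta_\infty\|_V+\|\nabla\theta-\nabla\theta_\infty\|_X+R^{-1}\|w\|_V\le Cs^{\sigma-1/2}.
$$
Finally, $v=\Lambda\theta+w/R$, $s\ge\max\{t,t^2/2\}$, and $1-2\sigma=\min\{3\gamma-3,\frac12\}$. This gives the stated rate. The assertion on the density follows from $R^3\rho\circ\eta=m/\det F$. ∎

### 6.3 Proof of Theorem 4

Use (6.1) with $\alpha=\beta=1$ and $w=v$. Since $\Gamma_b\ne\emptyset$, the form $a_F$ is coercive on $V$ for $F\in\mathcal U$, and constants depend on $m$ only through an upper bound. As long as $D(S)\le\delta$, the energy identity gives
$$
\|v(t)\|_H\le e^{-c_1t}\|v_0\|_H+C\|\pi\|_X\qquad(t\le S)
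$$
for some $c_1>0$. Then (6.3) with $\varepsilon=1$ gives
$$
D(S)\le C\big(\|v_0\|_Y+(1+S)\|\pi\|_X\big).
$$
If $c$ is small, the right side is at most $\delta/2$ whenever $S\le c/\|\pi\|_X$. Continuity of $D$, estimate (6.2) and the continuation principle give $T^*\ge c/\|\pi\|_X$, as in Step 3 above.

If $m$ is replaced by $\varepsilon m$, then $K(\tau,h)$ becomes $\varepsilon^{1/2}K(\tau/\varepsilon,h)$. The norm of $v_0$ in the new space $Y$ is therefore $O(\varepsilon^{1/4})$, while $\pi$ becomes $\varepsilon^\gamma\pi$. The last assertion follows. ∎
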